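# Correlated Sampling of Arbitrary Trajectories; $\exp(\Theta(\log^{3/2} n))$ Queries Are Necessary and Sufficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study correlated sampling of length-$n$ sequences whose distribution is given by a next-symbol oracle. We show that the information-theoretically optimal agreement probability is attained, up to any fixed additive error, with $\exp(O(\log^{3/2}n))$ queries. Conversely, $\exp(\Omega(\log^{3/2}n))$ queries are necessary for any guarantee that does not degrade with $n$. Previous methods either take exponential time or lose a factor $\sqrt n$. As an application, every algorithm making $k$ adaptive statistical queries can be made replicable in polynomial time with $k^{1+c}$ samples, for any $c>0$, in place of about $k^2$.

## 1 Introduction

In correlated sampling, two parties hold similar distributions $P$ and $Q$ and share a random seed. Without communicating, each must sample from its own distribution, and the two samples should usually be equal. The primitive appears in similarity search [Bro97], LP rounding [KT02], parallel repetition [Hol07, BHH+08] and replicable learning [BGH+23]. At total variation distance $\Delta$, the disagreement probability can be made $2\Delta/(1+\Delta)$, and this is optimal in the worst case [BGH+20].

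Often the object being sampled is a trajectory, generated one step at a time from known conditional probabilities. Examples are the output of a language model, a sample from a Bayesian network, and the transcript of a noisy adaptive algorithm. Two runs then see slightly different probabilities, because of numerical error or because they use different data. We would like them to produce the same trajectory.

There are two known approaches. The first couples each step separately. It is fast, but its errors add up and it loses a factor $\sqrt n$. The second treats the whole trajectory as one symbol. It is optimal, but takes exponential time. Bun et al. [BGH+23] identified this cost as the obstacle to making stable algorithms replicable efficiently, and gave a cryptographic barrier for distributions that can only be sampled. That barrier says nothing when conditional probabilities are available. To our knowledge, neither a subexponential algorithm nor a superpolynomial lower bound was known in that case.

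**Our Contribution.** We determine the query complexity of this problem up to the constant in the exponent. Our application to sample reuse draws on an idea from the sparse Fourier transform of Nakos, Song and Wang [NSW19]. They round with randomly shifted grids, so that an adaptive computation has few possible trajectories and these do not depend on its estimation errors. They round the state of the computation, whereas we round the probability of each trajectory.

### 1.1 Preliminaries

Let $[n]=\{1,\dots,n\}$ with $n\ge2$, and let $\Sigma$ be a finite alphabet. An *oracle* $P$ returns a probability vector $P(\cdot\mid v)$ on $\Sigma$ for any string $v$ of length less than $n$. It defines $P(z)=\prod_t P(z_t\mid z_{<t})$ for strings of length at most $n$, and hence a distribution on $\Sigma^n$.

A *sampler* $S$ takes a random seed, queries an oracle adaptively, and outputs $S^P\in\Sigma^n\cup\{\bot\}$. It has *error* $\delta$ if for every $P$ the law of $S^P$ is within total variation distance $\delta$ of $P$. In $\Pr[S^P\neq S^Q]$ both runs use the same seed. Query bounds are worst case. Running times count operations on real numbers, including elementary functions.

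For probability densities $p,q$ we write
$$\Delta(p,q)=\tfrac12\int|p-q|,\qquad H^2(p,q)=1-\int\sqrt{pq}=\tfrac12\|\sqrt p-\sqrt q\|_2^2 .$$
Then $H^2\le\Delta\le\sqrt2H$. Telescoping $\sum_{|v|=t}\sqrt{P(v)Q(v)}$ over $t$ gives
$$H^2(P,Q)=\sum_{|v|<n}\sqrt{P(v)Q(v)}\;H^2\big(P(\cdot\mid v),Q(\cdot\mid v)\big).\tag{1}$$
Without arguments, $\Delta$ and $H$ refer to the pair $P,Q$.

### 1.2 Our result

**Theorem 1.1 (main result, informal version).** *Fix $\epsilon\in(0,1/10]$.*

1. *There is a sampler with error $\epsilon$ that makes $T=\exp(O(\log^{3/2}n))$ queries, runs in time $\mathrm{poly}(T,|\Sigma|)$, and for all $P,Q$ satisfies*
$$\Pr[S^P\ne S^Q]\le\frac{2\Delta}{1+\Delta}+\epsilon .$$
2. *Every sampler with error $1/10$ that agrees with probability at least $1/2$ whenever $\Delta\le\epsilon$ makes $\exp(\Omega(\log^{3/2}n))$ queries, even if $|\Sigma|=2$.*

The formal versions are Theorems A.7 and B.6. Table 1 compares them with earlier methods.

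| Reference | Queries | Disagreement |
|---|---|---|
| Symbol by symbol, e.g. [DMS24] | $n$ | $O(\sqrt n\,H)$ |
| [Bro97, KT02, Hol07] | $\lvert\Sigma\rvert^{O(n)}$ | $2\Delta/(1+\Delta)$ |
| Theorem A.7 | $n^{O(1/\sqrt c)}\delta^{-3}$ | $9n^cH+\delta$ |
| Theorem A.7 | $\exp(O(\epsilon^{-1}\log^{3/2}n))\,\delta^{-3}$ | $2\Delta/(1+\Delta)+\epsilon H+\delta$ |
| Theorem B.6 (lower bound) | $\exp(\Omega(\alpha^{-1}\log^{3/2}n))$ | $1/2$ whenever $H\le1/\alpha$ |

*Table 1. The first two samplers are exact, and ours have error $\delta$. The last row holds for $\alpha$ up to a small constant times $\sqrt{\log n}$.*

**Comparison between the guarantees.** Suppose that all conditional distributions of $P$ and $Q$ are within Hellinger distance $\xi$. By (1), $H\le\xi\sqrt n$. Symbol-by-symbol runs can separate after about $1/\xi$ steps, although the distributions stay close for about $1/\xi^2$ steps. Our sampler keeps the runs together for $\Omega(1/\xi^2)$ steps. In polynomial time it keeps them together for $\xi^{-2+c}$ steps, for any $c>0$.

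The sampler also lets an adaptive algorithm reuse its data. An algorithm is *$\beta$-replicable* [ILPS22] if two runs with the same seed and independent samples have equal outputs with probability at least $1-\beta$.

**Theorem 1.2 (adaptive statistical queries, informal version).** *For every fixed $c>0$, any algorithm making $k$ adaptive statistical queries of tolerance $\tau$ has a $\beta$-replicable simulation with $O(k^{1+c}/(\tau\beta)^2)$ samples and polynomial time overhead. With quasi-polynomial overhead, $O(k/(\tau\beta)^2)$ samples suffice.*

The published efficient simulations need a number of samples quadratic in $k$, up to logarithms [ILPS22, HIK+24]. Near-linear dependence was available only in exponential time, through [BGH+23]. Even non-adaptive queries require $\tilde\Omega(k/(\tau\beta)^2)$ samples [HIK+24].

**Remark 1.3.** The lower bound concerns oracle access, and does not rule out faster samplers for structured families. For polynomially many queries, we place the best coefficient of $H$ between $\Omega(\sqrt{\log n})$ and $n^c$. We do not close that gap.

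### 1.3 Summary of previous random shift based techniques

Saks and Zhou [SZ99] shift and round intermediate results in order to reuse random bits. In [NSW19], estimates of $O(k)$ Fourier coefficients are shifted and rounded. They then coincide with the rounded true coefficients, so the same samples can serve in the next iteration. Replicable statistical queries [ILPS22] use the same operation.

These arguments take a union bound over the rounded quantities, so $n$ quantities need accuracy about $1/n$ each. In [NSW19] this costs only a logarithmic factor, since the error there decreases geometrically. With statistical error it costs $n^2$ samples.

### 1.4 Global samplers: a quick overview

An optimal sampler gives each $z\in\Sigma^n$ an exponential clock $E(z)$ and returns the minimizer of $E(z)/P(z)$; see [DMS24]. Kindler, O'Donnell, Rao and Wigderson [KORW08] round a vector in $\mathbb R^n$ by trying shifts until one is accepted, using a squared-sine acceptance rule. Accuracy $1/\sqrt n$ per coordinate then suffices. Both procedures inspect exponentially many candidates.

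For trajectories there is a further difficulty. The distribution of the later steps is unknown until the earlier ones have been chosen.

### 1.5 Overview of our technique

#### 1.5.1 Weights and random shifts

We maintain a population of weighted prefixes. Extending them by one symbol splits their weights, so the population must be thinned.

Suppose a prefix has weight $rW$, where $W$ is a reference weight. Draw a shift $s\in[0,1)$ and keep one copy of weight $W$ for each point of $s+\mathbb Z$ in $[0,r)$. This rounding is unbiased, and is familiar from resampling in particle filters [Kit96]. However, it is discontinuous in $r$, which again forces a union bound.

We instead give the copy at grid point $u$ the weight $W\varphi(u/r)$. Here $\varphi$ is the squared-sine window of [KORW08], placed on a logarithmic scale with width $K$. This rounding has two costs:

- The new weight can be $e^K$ times the reference weight.
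- The squared Hellinger distance accumulated since the reference was fixed is multiplied by $1+O(1/K^2)$.

#### 1.5.2 $\exp(O(\log^{3/2}n))$ queries suffice

The reference will be the weight of an ancestor. Using the parent lets weights reach $e^{Kn}$. Using the root multiplies the distance $n$ times.

At time $t$ we use the ancestor at the time obtained by deleting the lowest one-bit of $t$. This is the schedule of the binary tree mechanism for private counting [DNPR10, CSS11]. Both costs are now paid only $O(\log n)$ times. Taking $K\approx\sqrt{\log n}$ keeps the distance under control, and the weights stay below $\exp(O(\log^{3/2}n))$. A population of comparable size then suffices.

#### 1.5.3 $\exp(\Omega(\log^{3/2}n))$ queries are necessary

We put independent Gaussian labels on the binary tree and let them determine the conditional probabilities. Let $w_t$ be the probability that the sampler outputs a given length-$t$ prefix, conditioned on all labels outside its subtree.

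With $T$ queries, $\ln w_t$ must stay in a window of width $O(\log(nT))$ along the output. On the other hand, agreement implies that smoothly tilting the labels along the output is hard to detect. At most scales, such a tilt moves $\ln w_t$ by about $\sqrt{\log n}$. These movements add up over $\log n$ scales.

The exponent $3/2$ also occurs in the small ball problem for the Brownian sheet [Tal94] and in the lower bound of Bairaktari and Larsen for private continual counting [BL26]. Our way of adding up the scales is modeled on the latter. We use no theorem from either paper.

## References

[BGH+20] M. Bavarian, B. Ghazi, E. Haramaty, P. Kamath, R. Rivest, M. Sudan. Optimality of correlated sampling strategies. *Theory of Computing*, 2020.

[BGH+23] M. Bun, M. Gaboardi, M. Hopkins, R. Impagliazzo, R. Lei, T. Pitassi, S. Sivakumar, J. Sorrell. Stability is stable: connections between replicability, privacy, and adaptive generalization. *STOC*, 2023.

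[BHH+08] B. Barak, M. Hardt, I. Haviv, A. Rao, O. Regev, D. Steurer. Rounding parallel repetitions of unique games. *FOCS*, 2008.

[BL26] K. Bairaktari, K. G. Larsen. The binary tree mechanism is optimal for approximate differentially private continual counting. Preprint, 2026.

[Bro97] A. Broder. On the resemblance and containment of documents. *Compression and Complexity of Sequences*, 1997.

[CSS11] T.-H. H. Chan, E. Shi, D. Song. Private and continual release of statistics. *ACM TISSEC*, 2011.

[DMS24] M. Daliri, C. Musco, A. T. Suresh. Coupling without communication and drafter-invariant speculative decoding. Preprint, 2024.

[DNPR10] C. Dwork, M. Naor, T. Pitassi, G. Rothblum. Differential privacy under continual observation. *STOC*, 2010.

[HIK+24] M. Hopkins, R. Impagliazzo, D. Kane, S. Liu, C. Ye. Replicability in high dimensional statistics. *FOCS*, 2024. arXiv:2406.02628.

[Hol07] T. Holenstein. Parallel repetition: simplifications and the no-signaling case. *STOC*, 2007.

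[ILPS22] R. Impagliazzo, R. Lei, T. Pitassi, J. Sorrell. Reproducibility in learning. *STOC*, 2022.

[Kit96] G. Kitagawa. Monte Carlo filter and smoother for non-Gaussian nonlinear state space models. *J. Comput. Graph. Statist.*, 1996.

[KORW08] G. Kindler, R. O'Donnell, A. Rao, A. Wigderson. Spherical cubes and rounding in high dimensions. *FOCS*, 2008.

[KT02] J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. *J. ACM*, 2002.

[NSW19] V. Nakos, Z. Song, Z. Wang. (Nearly) sample-optimal sparse Fourier transform in any dimension; RIPless and filterless. *FOCS*, 2019.

[SZ99] M. Saks, S. Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. *JCSS*, 1999.

[Tal94] M. Talagrand. The small ball problem for the Brownian sheet. *Ann. Probab.*, 1994.

## A Algorithm for Correlated Sampling

Section A.1 lifts $P$ to a density on a larger space. Section A.2 gives the algorithm, which evaluates that density on randomly shifted grids. Section A.3 contains the analysis.

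### A.1 Notations

Let $L=\lfloor\log_2n\rfloor+1$. For $t\in[n]$, let $b(t)$ be the largest power of two dividing $t$, and put $t^-=t-b(t)$. The *chain* of $t$ is the list of positive terms of $t,t^-,(t^-)^-,\dots$. It has at most $L$ terms.

Fix $K\ge2$ and $\delta\in(0,1)$, and set
$$\sigma=\frac{4\pi^2}{K^2},\qquad \eta=(1+\sigma)^L-1,\qquad \zeta=\frac\delta5,$$
$$M=3ne^{K(L+1)},\qquad N=\lceil M/\zeta^2\rceil,\qquad T=\lceil N(n+1)/\zeta\rceil .$$

**Definition A.1 (window).** Let $\psi(\xi)=\sqrt{2/K}\sin(\pi\xi/K)$ on $[0,K]$, and $\psi=0$ elsewhere. For $u,r>0$, put
$$\varphi(u)=\frac{\psi(\ln(1/u))^2}{u},\qquad \varphi_r(u)=\frac{\varphi(u/r)}{r}=\frac{\psi(\ln r-\ln u)^2}{u}.$$
Both are zero at $u=0$, and both are probability densities on $[0,\infty)$. Moreover $\varphi\le e^K$, and $\varphi$ is positive exactly on $(e^{-K},1)$.

**Definition A.2 (lifted weights).** Equip $Y_t=(\Sigma\times[0,\infty))^t$ with the product of counting and Lebesgue measures. For a point $(z_1,u_1,\dots,z_n,u_n)$, let $W_0=1$ and define recursively
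$$V_t=W_{t-1}\,P(z_t\mid z_{<t}),\qquad r_t=V_t/W_{t^-}\quad(\text{when }W_{t^-}>0).$$
If $V_t=0$, let $W_t=0$. Otherwise all earlier weights are positive, and we let
$$W_t=V_t\,\varphi_{r_t}(u_t)=W_{t^-}\,\varphi(u_t/r_t).\tag{2}$$
Thus $W_t$ is a function on $Y_t$, and $V_t$ is a function on $Y_{t-1}\times\Sigma$. Primes denote the same objects for $Q$.

**Definition A.3 (shifted forest).** The forest has $N$ roots. A node $v$ of depth less than $n$ has a child $(v,a,j)$ for each $a\in\Sigma$ and each integer $j\ge0$.

The seed consists of independent uniform shifts $s(v,a)\in[0,1)$, together with independent rate-one exponential clocks $E(v)$ for the nodes of depth $n$, called leaves.

A node $v$ of depth $t$ has a position $y(v)\in Y_t$. Roots have the empty position, and the position of $(v,a,j)$ is $y(v)$ followed by $(a,\,j+s(v,a))$. Let $z(v)\in\Sigma^t$ be the string of symbols in $y(v)$, and let $W(v)=W_t(y(v))$.

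The positions and clocks do not depend on the oracle. Only the weights do.

### A.2 Algorithm

The algorithm lists the nodes of positive weight and holds a race among the leaves.

**Algorithm 1** Correlated sampling by random shift and soft rounding

1. Let $\mathcal L_0$ be the set of roots, each with weight $1$.
2. For $t=1,\dots,n$, for each $v\in\mathcal L_{t-1}$, query $P(\cdot\mid z(v))$. Then, for each $a\in\Sigma$:
   - Let $\bar v$ be the node of depth $t^-$ on the path to $v$, possibly $v$ itself.
   - Set $r\leftarrow W(v)P(a\mid z(v))/W(\bar v)$.
   - For each integer $j\ge0$ with $e^{-K}r<j+s(v,a)<r$, add $(v,a,j)$ to $\mathcal L_t$ with weight $W(\bar v)\,\varphi\big((j+s(v,a))/r\big)$.
3. If at any moment more than $T$ nodes have been created, or if $\mathcal L_n$ is empty, return $\bot$.
4. Return $z(v)$ for the $v\in\mathcal L_n$ that minimizes $E(v)/W(v)$.

### A.3 Analysis

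We first show that the lifted density is bounded and has small support.

**Lemma A.4 (properties of the lift).** *$W_n$ is a probability density with marginals $W_t$ and $V_t$. For every $t$:*

1. *$\int W_t\,du_1\cdots du_t=P(z_{\le t})$.*
2. *$W_t\le e^{KL}$.*
3. *The set $\{W_t>0\}\subseteq Y_t$ has measure at most $1$.*

*Proof.* By definition, $\int W_t\,du_t=V_t$ and $\sum_{z_t}V_t=W_{t-1}$. This gives the first assertion, and Part 1 follows by induction.

By (2), wherever $W_t>0$ it is the product of $\varphi(u_i/r_i)$ over the chain of $t$. This gives Part 2.

Under the density $W_n$, the ratio $u_i/r_i$ has density $\varphi$ conditionally on all earlier variables. These ratios are therefore independent. Each satisfies $\mathbf E[1/\varphi(u_i/r_i)]=1-e^{-K}\le1$. The measure of $\{W_t>0\}$ equals $\mathbf E[1/W_t]$, which is thus at most $1$. ∎

The next lemma is the main step. It shows that lifting barely separates two distributions.

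**Lemma A.5 (distance between lifts).** *For all oracles $P,Q$,*
$$H^2(W_n,W_n')\le(1+\eta)H^2,\qquad \Delta(W_n,W'_n)\le\Delta+\sqrt{2\eta}\,H .$$

*Proof.* **(One window.)** Let $r,r'>0$ and $\theta=\ln(r/r')$. Since $\|d\psi/d\xi\|_2=\pi/K$,
$$H^2(\varphi_r,\varphi_{r'})=\tfrac12\|\psi-\psi(\cdot+\theta)\|_2^2\le\frac{\pi^2\theta^2}{2K^2}.$$
Also $(\sqrt r-\sqrt{r'})^2=4\sqrt{rr'}\sinh^2(\theta/4)\ge\sqrt{rr'}\,\theta^2/4$. Hence
$$\sqrt{rr'}\,H^2(\varphi_r,\varphi_{r'})\le\tfrac\sigma2(\sqrt r-\sqrt{r'})^2.\tag{3}$$

**(Loss from symbols.)** Let $A_t=\int\sqrt{W_tW'_t}$ and $B_t=\int\sqrt{V_tV'_t}$, so that $A_0=1$. Put
$$a_t=A_{t-1}-B_t=\int\sqrt{W_{t-1}W'_{t-1}}\;H^2\big(P(\cdot\mid z_{<t}),Q(\cdot\mid z_{<t})\big)\ge0 .$$
By Cauchy–Schwarz and Lemma A.4, the integral of $\sqrt{W_{t-1}W'_{t-1}}$ over the $u$ variables is at most $\sqrt{P(z_{<t})Q(z_{<t})}$. So (1) gives $\sum_ta_t\le H^2$.

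**(Loss from rounding.)** By (2) and (3),
$$B_t-A_t=\int_{V_tV'_t>0}\sqrt{V_tV'_t}\,H^2(\varphi_{r_t},\varphi_{r'_t})\le\frac\sigma2\int_{W_{t^-}W'_{t^-}>0}\sqrt{W_{t^-}W'_{t^-}}\,\big(\sqrt{r_t}-\sqrt{r'_t}\big)^2 .$$
Fix the variables up to time $t^-$. Then $r_t$ and $r'_t$ are probability densities in the remaining variables. Expanding the square shows that the last integral equals $2(A_{t^-}-B_t)$. Therefore
$$A_{t^-}-A_t\le(1+\sigma)(A_{t^-}-B_t)=(1+\sigma)(A_{t^-}-A_{t-1}+a_t).\tag{4}$$

**(Induction.)** We claim that if $b(t)=2^j$, then
$$A_{t^-}-A_t\le(1+\sigma)^{j+1}\sum_{t^-<i\le t}a_i .$$
The interval $(t^-,t-1]$ is a disjoint union of intervals $(i^-,i]$ with $b(i)<2^j$, and it is empty if $j=0$. So the claim follows from (4) by induction on $j$. Summing it over the chain of $n$ gives $1-A_n\le(1+\sigma)^LH^2$, the first assertion.

**(Total variation.)** For $z\in\Sigma^n$ let $m_z=\min(P(z),Q(z))$. When $m_z>0$, let $q_z,q_z'$ be the conditional densities of $(u_1,\dots,u_n)$ given $z$ under the two lifts. Then
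$$1-\Delta(W_n,W_n')=\int\min(W_n,W_n')\ge1-\Delta-\sum_zm_z\,\Delta(q_z,q'_z).$$
We have $\sum_z m_z\le1$ and $m_z\le\sqrt{P(z)Q(z)}$. By Cauchy–Schwarz, the square of the last sum is at most
$$2\sum_z\sqrt{P(z)Q(z)}\,H^2(q_z,q_z')=2\big(1-H^2-A_n\big)\le2\eta H^2 .\qquad∎$$

For a function $F$ on $Y_n$, define $\widehat F=\frac1N\sum_{\text{leaves }v}F(y(v))$.

**Lemma A.6 (property of the shifted forest).** *The expected number of nodes of positive weight is at most $N(n+1)$. If $0\le F\le W_n$, then $\mathbf E\widehat F=\int F$ and $\mathbf E\,|\widehat F-\int F|\le\zeta$.*

*Proof.* The position of a fixed node of depth $t$ is uniform on a unit cell of $Y_t$. Within one tree these cells partition $Y_t$. Hence the sum of any nonnegative function over these positions has expectation equal to its integral. This gives $\mathbf E\widehat F=\int F$. With Part 3 of Lemma A.4, it also bounds the number of nodes.

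Let $Z_t$ be the total weight at depth $t$ in one tree. Condition on the shifts that determine depth $t-1$. Then $Z_t$ is a sum of independent nonnegative terms, one for each pair $(v,a)$, whose means sum to $Z_{t-1}$.

A term consists of at most $r_t+1$ weights, each at most $W_{t^-}e^K$. It is therefore at most $(V_t+W_{t^-})e^K\le2e^{K(L+1)}$. So $Z_t$ is a martingale with conditional variance at most $2e^{K(L+1)}Z_{t-1}$, and
$$\mathbf EZ_n^2\le1+2ne^{K(L+1)}\le M .$$
The trees are independent and $F\le W_n$, so $\mathbf{Var}\,\widehat F\le M/N\le\zeta^2$. ∎

We can now state the upper bound in full.

**Theorem A.7 (upper bound, formal version).** *Algorithm 1 makes at most $T=O(n^2e^{K(L+1)}\delta^{-3})$ queries, runs in time $\mathrm{poly}(T,|\Sigma|)$, and has error $\delta$. Every output $z\neq\bot$ has $P(z)>0$. For all $P,Q$,*
$$\Pr[S^P\ne S^Q\text{ or }S^P=\bot]\le\frac{2\Delta}{1+\Delta}+2\sqrt{2\eta}\,H+\delta .\tag{5}$$
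*In particular, for $\epsilon,c\in(0,1]$:*

1. *With $K=8\pi\sqrt L/\epsilon$, the middle term is at most $\epsilon H$, and $T=\exp(O(\epsilon^{-1}\log^{3/2}n))\,\delta^{-3}$.*
2. *With $K=2\pi/\sqrt c$, the right side is at most $9n^cH+\delta$, and $T=n^{O(1/\sqrt c)}\delta^{-3}$.*

*Proof.* There is at most one query per node, and $W(v)>0$ implies $P(z(v))>0$. By Lemma A.6 and Markov's inequality, each run exceeds $T$ nodes with probability at most $\zeta$. We analyze the algorithm without this limit and then add these probabilities. We interpret $0/0$ as $0$.

**(Error.)** Given the shifts, the race selects a leaf with probability proportional to its weight. For $\mathcal B\subseteq\Sigma^n$, let $F=W_n\mathbf 1[z\in\mathcal B]$. The output lies in $\mathcal B$ with probability $\mathbf E[\widehat F/\widehat{W_n}]$. Since $|\widehat F/\widehat{W_n}-\widehat F|\le|1-\widehat{W_n}|$, this is within $\zeta$ of $\int F=P(\mathcal B)$. The error, including the limit on nodes, is at most $2\zeta$.

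**(Agreement.)** Given the shifts, a leaf $v$ with both weights positive wins both races with probability
$$\Big(\sum_{v'}\max\Big\{\frac{W(v')}{W(v)},\frac{W'(v')}{W'(v)}\Big\}\Big)^{-1}\ge\frac{\min(W(v),W'(v))}{\sum_{v'}\max(W(v'),W'(v'))}.$$
Let $F=\min(W_n,W_n')$, $G=W_n+W'_n-F$ and $D=\Delta(W_n,W_n')$. Both runs select the same leaf with probability at least $\mathbf E[\widehat F/\widehat G]$.

Lemma A.6 gives $\mathbf E\widehat F=1-D$ and $\mathbf E|\widehat G-(1+D)|\le3\zeta$. Since $\widehat F\le\widehat G$,
$$\mathbf E\big[\widehat F/\widehat G\big]\ge\frac{\mathbf E\widehat F}{1+D}-\mathbf E\big|\widehat G-(1+D)\big|\ge1-\frac{2D}{1+D}-3\zeta .$$
The function $2x/(1+x)$ is increasing and $2$-Lipschitz for $x\ge0$. Lemma A.5, together with $2\zeta$ for the limits on nodes, gives (5).

**(Seed and time.)** Each pair $(v,a)$ and each created node takes polynomial work. Two runs together read at most $k=2T(|\Sigma|+1)$ shifts and clocks. Their joint law is thus unchanged if these variables are only $k$-wise independent.

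The indices used satisfy $j<r_t\le W_{t-1}/W_{t^-}\le e^{KL}$. So the variables can be named by integers $x$ of polynomial length. For independent uniform $c_i\in[0,1)$, the values $\sum_{i<k}c_ix^i\bmod1$ are $k$-wise independent and uniform, because the Vandermonde matrix is a nonsingular integer matrix. Clocks are obtained by taking logarithms. Hence a seed of $k$ uniform reals suffices.

**(Parameters.)** In Part 1, $\sigma L=\epsilon^2/16$, so $\eta\le e^{\sigma L}-1\le\epsilon^2/8$. In Part 2, $\sigma=c$, so $\sqrt\eta\le e^{cL/2}\le2n^c$. Combine this with $2\Delta\le2\sqrt2H$. ∎

## B Lower Bound for Correlated Sampling

Throughout this section, $\Sigma=\{\pm1\}$ and $\alpha\ge1$. We consider a sampler $S$ with $T$ queries and error $1/10$ such that
$$\Pr[S^P=S^Q]\ge1/2\quad\text{whenever }H(P,Q)\le1/\alpha .\tag{6}$$

### B.1 Notations

Padding with deterministic symbols turns $S$ into a sampler for any shorter length. We may therefore assume that $n=4^{3d}$ for an integer $d\ge7$. Set
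$$\ell=4^{2d},\qquad \rho=1-\frac1{10\alpha^2n},\qquad\kappa=\frac{\sqrt d}{10^5\alpha}.$$
Split $[n]$ into consecutive *blocks* of length $\ell$. The *subtree* of a string $v$ consists of $v$ and its extensions. We write $\gamma$ for the standard Gaussian density in any dimension.

### B.2 Hard instance

Let $\Theta=(\theta_v)_{|v|<n}$ be independent standard Gaussian *labels*, and define
$$P_\Theta(a\mid v)=\frac{1+\sin(a\theta_v)}2 .$$
For a path $z\in\{\pm1\}^n$, let $x_t=z_t\theta_{z_{<t}}$. For fixed $z$, the vector $x\in\mathbb R^n$ is standard Gaussian and independent of the labels off the path. Call $(z,\Theta)$ *good* if $x$ has average at least $1/2$ on every block.

Let $\Theta'=\rho\Theta+\sqrt{1-\rho^2}\,\Theta''$, where $\Theta''$ is an independent copy of $\Theta$.

**Lemma B.1 (a stable seed).** *For some fixed seed, the disjoint sets*
$$A_z=\{\Theta:\ S^{P_\Theta}=z\text{ and }(z,\Theta)\text{ is good}\}$$
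*satisfy $\sum_z\Pr[\Theta\in A_z,\ \Theta'\in A_z]\ge1/4$.*

*Proof.* Since $(1+\sin\theta)/2=\sin^2(\theta/2+\pi/4)$, the squared Hellinger distance between the two conditional distributions at $v$ is at most $(\theta_v-\theta'_v)^2/8$. This bound has mean $(1-\rho)/4$ and is independent of $P_\Theta(v)P_{\Theta'}(v)$. By (1),
$$\mathbf EH^2(P_\Theta,P_{\Theta'})\le\frac{n(1-\rho)}4=\frac1{40\alpha^2}.$$
By Markov's inequality and (6), the two outputs agree with probability at least $39/80$.

If $\Theta$ is random and $z\sim P_\Theta$, the $x_t$ are independent with density $(1+\sin x)\gamma(x)$. They have mean $e^{-1/2}>0.6$ and variance at most $1$. By Chebyshev's inequality and a union bound, $(z,\Theta)$ is good except with probability $100n/\ell^2\le0.01$.

Each output of $S$ is therefore a good path except with probability $0.11$. Since $39/80-0.22>1/4$, averaging over the seed finishes the proof. ∎

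Fix this seed. Modify $S$ so that before it queries or outputs a string, it queries all proper prefixes of that string in order. Let $E_v$ be the event that $v$ is queried or, if $|v|=n$, that $v$ is output. Then:

- $E_v$ does not depend on the labels in the subtree of $v$.
- $A_z\subseteq E_v$ for every prefix $v$ of $z$.
- $\sum_{|v|=t}\Pr[E_v]\le T+1$ for each $t$.

### B.3 Analysis

We first replace the output distribution by a smooth one. Let $\nu$ be the measure on pairs $(z,\Theta)$ given by counting measure times Gaussian measure.

Let $\mathsf N_v$ be the Gaussian noise operator with correlation $\sqrt\rho$, acting only on the labels of the proper prefixes of $v$. It averages a function after replacing each such label $\theta$ by $\sqrt\rho\,\theta+\sqrt{1-\rho}\,\xi$, with independent standard Gaussians $\xi$. Define
$$g(z,\Theta)=(\mathsf N_z\mathbf 1_{A_z})(\Theta),\qquad f=\max(g-\tfrac1{16},0),\qquad w=\frac{f^2}{\int f^2\,d\nu}.$$

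Let $O_t$ consist of the prefix $v=z_{\le t}$ and all labels outside the subtree of $v$. Thus $O_t$ determines $O_{t-1}$ and $x_{\le t}$, and it does not involve $x_{>t}$. Let $\nu_t$ be counting measure times Gaussian measure on the values of $O_t$. Under $w\,d\nu$, the density of $O_t$ with respect to $\nu_t$ is
$$w_t=\mathsf E_v\sum_{z\text{ extending }v}w(z,\cdot),$$
where $\mathsf E_v$ averages over the labels in the subtree of $v$.

**Lemma B.2 (smoothed output).** *The density $w$ is well defined, and:*

1. *$w_t\le8$ and $\nu_t\{w_t>0\}\le16(T+1)$ for all $t\in[n]$.*
2. *$\int\|\nabla_x\sqrt w\|^2\,d\nu\le80\alpha^2n$.*
3. *If $J$ is a nonempty union of blocks, then $\Pr_w[\sum_{t\in J}x_t<|J|/4]\le0.01$.*

*Proof.* Let $\mathsf N$ be the same noise operator acting on all labels. It is $\mathsf N_z$ followed by an $L^2$ contraction. Hence
$$\Pr[\Theta\in A_z,\Theta'\in A_z]=\|\mathsf N\mathbf 1_{A_z}\|_2^2\le\|\mathsf N_z\mathbf 1_{A_z}\|_2^2 .$$
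Thus $\int g^2d\nu\ge1/4$, while $\int g\,d\nu\le1$ and $0\le g\le1$. Since $f^2\ge g^2-g/8$, we get $\int f^2d\nu\ge1/8$ and $w\le8g$.

**Part 1.** If $z$ extends $v$, then $\mathsf E_v\mathsf N_z=\mathsf N_v\mathsf E_v$. The sets $A_z$ are disjoint, so $w_t\le8\,\mathsf N_v\mathsf E_v\sum_z\mathbf 1_{A_z}\le8$.

Also $g(z,\cdot)\le\mathsf N_z\mathbf 1_{E_v}=\mathsf N_v\mathbf 1_{E_v}$, and the last function does not depend on the subtree of $v$. Hence $w_t>0$ implies $\mathsf N_v\mathbf 1_{E_v}>1/16$. By Markov's inequality, that set has $\nu_t$-measure at most $16\sum_{|v|=t}\Pr[E_v]$.

**Part 2.** The operator $\mathsf N_z$ multiplies the component of Hermite degree $j$ in $x$ by $\rho^{j/2}$. Therefore
$$\int\|\nabla_xg\|^2d\nu\le\Big(\max_jj\rho^j\Big)\sum_z\Pr[A_z]\le\frac1{1-\rho}=10\alpha^2n .$$
Now use $\|\nabla_xf\|\le\|\nabla_xg\|$ almost everywhere, and $\int f^2d\nu\ge1/8$.

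**Part 3.** Since $\mathsf N_z$ is self-adjoint, the measure $g\,d\nu$ arises from $\mathbf 1_{A_z}d\nu$ by adding the noise to $x$. Before the noise, the sum over $J$ is at least $|J|/2$. Afterwards it is at least $0.45|J|$ plus a centered Gaussian of variance $(1-\rho)|J|$.

By Chebyshev's inequality, the event in question has mass at most $25(1-\rho)$ under $g\,d\nu$. Under $w\,d\nu$ its probability is at most $200(1-\rho)\le0.01$. ∎

From now on, probabilities and expectations refer to $w\,d\nu$. Define $X_t=\ln w_t(O_t)$, which is finite almost surely. For an interval $I\subseteq[n]$, let
$$\operatorname{osc}(I)=\max_{t\in I}X_t-\min_{t\in I}X_t,\qquad \operatorname{mid}(I)=\tfrac12\Big(\max_{t\in I}X_t+\min_{t\in I}X_t\Big).$$

**Lemma B.3 (few queries give small oscillation).** $\mathbf E\operatorname{osc}([n])\le\ln(128\,n(T+1))$.

*Proof.* We have $X_t\le\ln8$ and $\mathbf Ee^{-X_t}=\nu_t\{w_t>0\}\le16(T+1)$. By Jensen's inequality, $\mathbf E\max_t(-X_t)\le\ln\sum_t\mathbf Ee^{-X_t}\le\ln(16n(T+1))$. ∎

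To show that the oscillation is large, we translate the labels along the path. For $h\in\mathbb R^n$, let $\tau_h$ replace $x$ by $x+h$, leaving $z$ and the other labels fixed.

Let $\lambda$ be $\nu$ with the Gaussian measure on $x$ replaced by Lebesgue measure. It is invariant under $\tau_h$, and our distribution has density $p=w\,\gamma(x)$ with respect to it. Put $p^h=p\circ\tau_h$.

**Lemma B.4 (effect of a translation).** *If $\Delta(p,p^h)\le0.01$, then with probability at least $0.97$, simultaneously for all $t$,*
$$\Big|X_t\circ\tau_h-X_t-\sum_{i\le t}\big(h_ix_i+h_i^2/2\big)\Big|\le\ln2 .$$

*Proof.* Using Lebesgue measure for $x_{\le t}$, the density of $O_t$ under $p$ is $p_t=w_t\,\gamma(x_{\le t})$. Under $p^h$ it is $p_t\circ\tau_h$, because $O_t$ does not involve $x_{>t}$. The expression inside the absolute value is therefore $\ln R_t$, where $R_t=(p_t\circ\tau_h)/p_t$ is the likelihood ratio of $O_t$.

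Let $B_+$ and $B_-$ be the events that $R_t$ first leaves $[1/2,2]$ upward and downward, respectively. A first exit at time $t$ is determined by $O_t$. Summing over the exit time gives $p^h(B_+)\ge2p(B_+)$ and $p^h(B_-)\le p(B_-)/2$. Hence $p(B_+)\le0.01$ and $p(B_-)\le0.02$. ∎

Repeatedly split $[n]$ into four equal parts. Let $\mathcal I$ be the resulting family of intervals of lengths $n,n/4,\dots,4\ell$, which has $d$ levels. For $I\in\mathcal I$, let $I_1,\dots,I_4$ be its parts from left to right, and write $I_5=I_1$. For $i\in\{1,2\}$, define
$$D_{I,i}=\operatorname{mid}(I_{i+2})-\operatorname{mid}(I_i),\qquad e_{I,i}=\sqrt{2/|I|}\,\big(\mathbf 1_{I_{i+1}}-\mathbf 1_{I_{i+3}}\big)\in\mathbb R^n .$$
Give the pair $(I,i)$ the weight $|I|/(2n)$. The total weight is $d$.

**Lemma B.5 (fluctuation at most scales).** *If $\kappa\ge1$, the pairs with $\mathbf E|D_{I,i}|\ge0.4\kappa$ have total weight at least $d/2$.*

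*Proof.* **(Most directions are smooth.)** The function $\sqrt w$ is bounded and Lipschitz in $x$. Gaussian integration by parts gives $\int\langle x,\nabla_xw\rangle\, d\nu=\mathbf E\|x\|^2-n$. With Lemma B.2,
$$\int\|\nabla_x\sqrt p\|^2d\lambda=\int\big\|\nabla_x\sqrt w-\tfrac12x\sqrt w\big\|^2d\nu=\int\|\nabla_x\sqrt w\|^2d\nu+\frac n2-\frac{\mathbf E\|x\|^2}4\le81\alpha^2n .$$

The vectors $e_{I,i}$ are orthonormal. Indeed, the two vectors of one interval have disjoint supports, and each vector has sum zero and is constant on every part of its interval.

Let $F_{I,i}=\int\langle e_{I,i},\nabla_x\sqrt p\rangle^2d\lambda$. Bessel's inequality gives
$$\sum_{I,i}\frac{|I|}{2n}\cdot\frac{F_{I,i}}{|I|}\le\frac{81\alpha^2}2 .$$
So the pairs with $F_{I,i}/|I|\le81\alpha^2/d$ have total weight at least $d/2$. Fix such a pair and write $D=D_{I,i}$.

**(The translation is hard to detect.)** Let
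$$h=\frac{64\kappa}{|I|}\big(\mathbf 1_{I_{i+1}}-\mathbf 1_{I_{i+3}}\big).$$
This is a multiple of $e_{I,i}$, and $\|h\|^2=2048\kappa^2/|I|$. Therefore
$$\Delta(p,p^h)^2\le\big\|\sqrt p-\sqrt{p^h}\big\|_2^2\le\|h\|^2F_{I,i}\le2048\cdot81\cdot\frac{\kappa^2\alpha^2}d<10^{-4}.$$

**(The translation moves $D$.)** The vector $h$ vanishes on $I_i$ and on $I_{i+2}$. So the sum in Lemma B.4 is constant as $t$ ranges over either of these intervals. Its value on $I_{i+2}$ exceeds its value on $I_i$ by at least
$$\frac{64\kappa}{|I|}\sum_{t\in I_{i+1}}x_t .$$
By Part 3 of Lemma B.2, this is at least $4\kappa$ with probability at least $0.99$. By Lemma B.4, with probability at least $0.96$,
$$D\circ\tau_h\ge D+4\kappa-2\ln2\ge D+2\kappa .$$

Let $q=\Pr[|D|<\kappa]$. Then $\Pr[D\circ\tau_h\ge\kappa]\ge q-0.04$. Applying $\tau_h$ changes the distribution by at most $0.01$ in total variation. Hence $1-q\ge q-0.05$, so $q\le0.525$ and $\mathbf E|D|\ge0.4\kappa$. ∎

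It remains to add up the scales.

**Theorem B.6 (lower bound, formal version).** *There is an absolute constant $c_0>0$ with the following property. Let $1\le\alpha\le c_0\sqrt{\log n}$. Every sampler on $\{\pm1\}^n$ that has error $1/10$ and satisfies (6) makes at least $\exp(c_0\,\alpha^{-1}\log^{3/2}n)$ queries.*

*Proof.* For small enough $c_0$, the hypothesis gives $\kappa\ge50$, and in particular $d\ge7$.

For subintervals $J,J'$ of $I$, the quantity $\operatorname{osc}(I)$ is at least both $\max_JX-\min_{J'}X$ and $\max_{J'}X-\min_JX$. That is,
$$\operatorname{osc}(I)\ge\tfrac12\big(\operatorname{osc}(J)+\operatorname{osc}(J')\big)+|\operatorname{mid}(J)-\operatorname{mid}(J')| .$$
Averaging over $(J,J')=(I_1,I_3)$ and $(I_2,I_4)$ gives
$$\operatorname{osc}(I)\ge\frac14\sum_{j=1}^4\operatorname{osc}(I_j)+\frac{|D_{I,1}|+|D_{I,2}|}2 .$$
Iterate this over the $d$ levels and apply Lemma B.5:
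$$\mathbf E\operatorname{osc}([n])\ge\sum_{I,i}\frac{|I|}{2n}\,\mathbf E|D_{I,i}|\ge0.2\,d\kappa .$$
Since $\ln(128n)\le5d$, Lemma B.3 yields
$$\ln(T+1)\ge0.2\,d\kappa-5d\ge0.1\,d\kappa=\frac{d^{3/2}}{10^6\alpha}.$$
As $d=\Theta(\log n)$, the theorem follows. ∎

Part 1 of Theorem 1.1 is Theorem A.7 with both accuracy parameters equal to $\epsilon/2$. Part 2 is Theorem B.6 with $\alpha=\sqrt2/\epsilon$.

## C Sample Reuse for Adaptive Statistical Queries

### C.1 Notations

A statistical query algorithm asks $k\ge2$ queries with values in $[0,1]$ about an unknown distribution $\mathcal D$. We include its coins in the shared seed and condition on them. After any sequence $v$ of answers, it asks a query $q_v$. A transcript is *valid* if every answer is within $\tau\in(0,1)$ of the mean of its query under $\mathcal D$.

Let $\Sigma=\{0,\tau,\dots,\lceil1/\tau\rceil\tau\}$. For $\mu\in[0,1]$ and $a\in\Sigma$, define
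$$\chi_\mu(a)=\cos^2\Big(\frac{\pi(\mu-a)}{2\tau}\Big)\,\mathbf 1\big[|\mu-a|<\tau\big].$$
This is a probability vector supported on at most two adjacent points. The vector $\sqrt{\chi_\mu}$ moves at speed $\pi/(2\tau)$ as $\mu$ varies, so
$$H^2(\chi_\mu,\chi_{\mu'})\le\frac{\pi^2(\mu-\mu')^2}{8\tau^2}.\tag{7}$$

### C.2 Algorithm

Draw one sample of size $m$ from $\mathcal D$. Let $\widehat\mu_v$ be the empirical mean of $q_v$ on this sample. Run Algorithm 1, with $n=k$, on the oracle $Q(\cdot\mid v)=\chi_{\widehat\mu_v}$. Return the output of the statistical query algorithm on the selected transcript.

Each oracle call reruns that algorithm on the answers $v$. The simulation therefore needs to rewind it, and does not apply to a live analyst.

### C.3 Analysis

As in [NSW19], we compare the run with a trajectory that does not depend on the sample.

**Theorem C.1 (adaptive statistical queries, formal version).** *Let $\beta\in(0,1)$ and $c\in(0,1]$. The simulation can be made $\beta$-replicable, with a valid transcript with probability at least $1-\beta/2$, in either of the following regimes:*

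1. *$m=O(k^{1+2c}/(\tau\beta)^2)$, using $k^{O(1/\sqrt c)}\beta^{-3}$ oracle calls.*
2. *$m=O(k/(\tau\beta)^2)$, using $\exp(O(\log^{3/2}k))\,\beta^{-3}$ oracle calls.*

*The remaining work is polynomial in $1/\tau$ and the number of calls.*

*Proof.* Let $\mu_v$ be the true mean of $q_v$, and let $P(\cdot\mid v)=\chi_{\mu_v}$. This oracle does not depend on the sample, and every transcript in its support is valid.

By (1), (7) and Cauchy–Schwarz,
$$H^2(P,Q)\le\frac{\pi^2}{8\tau^2}\sum_{t=0}^{k-1}\Big(\sum_{|v|=t}P(v)\,(\widehat\mu_v-\mu_v)^4\Big)^{1/2}.$$
For each fixed $v$,
$$\mathbf E(\widehat\mu_v-\mu_v)^4\le\frac1{4m^3}+\frac3{16m^2}\le\frac1{2m^2}.$$
The weights $P(v)$ do not depend on the sample. Jensen's inequality thus gives $\mathbf EH^2(P,Q)\le k/(\tau^2m)$.

Apply Theorem A.7 with $\delta=\beta/4$. The right side of (5) is at most $\alpha H+\beta/4$, where $\alpha=9k^c$ in the first regime, and $\alpha=4$ in the second (take $\epsilon=1$). Choose $m=\lceil16\alpha^2k/(\tau\beta)^2\rceil$. Then $\alpha\,\mathbf EH\le\beta/4$.

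Hence $S^Q=S^P\neq\bot$ with probability at least $1-\beta/2$, and in that case the transcript is valid. Two runs on independent samples share the same $S^P$, so they agree with probability at least $1-\beta$. ∎
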